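\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\Kos}{\mathsf K}
\newcommand{\Schub}{\mathfrak S}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}
\title{Lower-Upper Varieties, Schubert Polynomials, and Commuting Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

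\begin{abstract}
The ordinary and bumpless pipe dream formulas are two limits of one formula, which computes the class of a lower-upper variety. We prove that every lower-upper variety is normal and Cohen--Macaulay. The union of these varieties over a lower set in Bruhat order is also Cohen--Macaulay, and it is cut out of the lower-upper scheme by double Schubert polynomials. We compute the K-polynomials of lower-upper varieties, which deform the double Grothendieck polynomials.

For the identity permutation, we obtain the equations conjectured by Knutson (2005). It follows that the scheme of pairs of commuting complex matrices is reduced, normal, and Cohen--Macaulay. This is the Artin--Hochster conjecture in characteristic zero. By a second argument, based on a theorem of Ginzburg, we prove the same statement for every complex reductive Lie algebra.
\end{abstract}
\maketitle

\section{Introduction}

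Double Schubert polynomials can be written as sums over ordinary pipe dreams, or over the bumpless pipe dreams of Lam, Lee, and Shimozono \cite{LLS}. Weigandt \cite{Wei} extended the second formula to Grothendieck polynomials by way of alternating sign matrices, and observed that no weight preserving bijection relates the two models. Each model describes a degeneration of a matrix Schubert variety \cite{KM,KW}. Knutson and Zinn-Justin \cite{KZ} found a common source for them. Both are limits of a formula for the equivariant class of a larger space, the lower-upper variety $E_w$.

Fulton \cite{Ful} proved that matrix Schubert varieties are normal and Cohen--Macaulay, and he determined their ideals. Our aim is a corresponding theory for lower-upper varieties. Already for $w=\id$ this contains an old problem in commutative algebra, since Knutson \cite{Knu} introduced $E_{\id}$ as a degeneration of the variety of commuting matrices.

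We work over $\C$ throughout.

\subsection{Lower-upper varieties}
Write $\Mat$ for the space of $n\times n$ matrices, and $B_-$ and $B_+$ for the groups of invertible lower and upper triangular matrices. The {\bf lower-upper scheme} is
\[E=\{(X,Y)\in\Mat\times\Mat: (XY)_{ij}=(YX)_{ji}=0\text{ for all } i<j\}.\]
Let $A$ be its coordinate ring, and set
\[x_i=(XY)_{ii}\quad\text{and}\quad y_j=(YX)_{jj}.\]
Given $w\in S_n$, the {\bf lower-upper variety} $E_w$ is the closure of
\[E_w^\circ=\{(X,Y)\in E: X\in B_-wB_+\}.\]
Knutson showed that $E$ is a reduced complete intersection whose components are the $E_w$. Call $U\subseteq S_n$ an {\bf upper set} if $w\in U$ and $v\geq w$ in Bruhat order imply $v\in U$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item For all $w\in S_n$, the variety $E_w$ is normal and Cohen--Macaulay.
\item If $U$ is an upper set, then $\bigcup_{w\in U}E_w$ and $\bigcup_{w\notin U}E_w$ are Cohen--Macaulay. The ideal of $\bigcup_{w\notin U}E_w$ in $A$ is generated by the double Schubert polynomials $\Schub_v(\mathbf x;\mathbf y)$ with $v\in U$.
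\item The ideal of $E_{\id}$ in $A$ is $(x_1-y_1,\ldots,x_n-y_n)$.
\end{enumerate}
\end{theorem}

Knutson conjectured equations for each $E_w$, and part (3) is the case $w=\id$. We do not address the other cases.

Each alternating sign matrix $M$ determines an upper set $\{w:w\geq M\}$. Forgetting $Y$ maps the corresponding union onto the ASM variety of $M$. The union is always Cohen--Macaulay, although ASM varieties need not be equidimensional (see \cite{KW}).

\subsection{A deformation of Grothendieck polynomials}
Grade $\C[X,Y]$ multiplicatively by $\deg X_{ij}=z_i/u_j$ and $\deg Y_{ji}=tu_j/z_i$. Setting $z_i=q$, $u_j=1$, and $t=q^2$ recovers the standard grading. The {\bf K-polynomial} $\K(F)$ of a graded module $F$ is its Hilbert series multiplied by $\prod_{i,j}(1-z_i/u_j)(1-tu_j/z_i)$. Let $s_i$ exchange $z_i$ and $z_{i+1}$, and define
\[\pi_i(g)=\frac{z_{i+1}\,g-z_i\,s_i(g)}{z_{i+1}-z_i}\quad\text{and}\quad\theta_i(g)=\Big(1-t\frac{z_i}{z_{i+1}}\Big)\pi_i(g).\]

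\begin{theorem}\label{thm:K}
The K-polynomials $\K_w$ of the lower-upper varieties are determined by
\begin{gather}
\K_{w_0}=\prod_{i+j\leq n}(1-z_i/u_j)\prod_{i+j>n+1}(1-tu_j/z_i),\label{eq:top}\\
\K_{ws_i}=(\theta_i-t)\K_w\quad\text{if}\quad w(i)>w(i+1),\label{eq:rec}
\end{gather}
where $w_0$ is the longest permutation.
\end{theorem}

At $t=0$, this is the recursion for double Grothendieck polynomials in the variables $1-z_i$ and $1-u_j^{-1}$. So $\K_w$ deforms the bumpless pipe dream sum of \cite[Theorem~1.1]{Wei} at $\beta=-1$.

\begin{example}
Let $n=2$. Then $E_{21}$ is the linear space $X_{11}=Y_{22}=0$, and
\[\K_{12}=1-t\Big(\frac{z_1}{z_2}+\frac{u_2}{u_1}+1\Big)+t\frac{z_1}{u_1}+t^2\frac{u_2}{z_2}.\]
The negative terms record the equations $(XY)_{12}$, $(YX)_{21}$, and $\Schub_{21}=x_1-y_1$ of $E_{12}$. The last two terms record their syzygies.
\end{example}

\subsection{Commuting schemes}
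Let $J\subset\C[X,Y]$ be the ideal generated by the entries of $XY-YX$. A conjecture attributed to Artin and Hochster states that $\C[X,Y]/J$ is reduced and Cohen--Macaulay.

\begin{theorem}\label{thm:gl}
For all $n$, the ring $\C[X,Y]/J$ is a normal Cohen--Macaulay domain. It has a Gr\"obner degeneration to $\C[E_{\id}]$, so its Hilbert series is a specialization of the one given by Theorem~\ref{thm:K}.
\end{theorem}

The first assertion holds in all Lie types.

\begin{theorem}\label{thm:lie}
Let $\g$ be a complex reductive Lie algebra. The scheme $\{(a,b)\in\g\times\g:[a,b]=0\}$ is reduced, normal, and Cohen--Macaulay.
\end{theorem}

Hreinsd\'ottir \cite{Hre} verified the Cohen--Macaulay property for $4\times 4$ matrices by computer. Ginzburg \cite{Gin} proved that the normalization of the reduced commuting variety is Cohen--Macaulay. We use his work for Theorem~\ref{thm:lie}, but not for the other theorems. A preprint of Charbonnel \cite{Cha} announces a solution of the commuting scheme problem by a different method, which we do not use. We have not surveyed the most recent preprints on that problem. Theorem~\ref{thm:main} does not follow from a solution to it, because these properties need not pass from a scheme to its degenerations.

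On the open set $\det X\neq0$, Theorem~\ref{thm:main}(1) amounts to results of Bezrukavnikov--Riche \cite{BR} and Breuil--Hellmann--Schraen \cite{BHS} on components of Steinberg-type schemes. The passage to commuting matrices requires all of $E_{\id}$, including the origin. Our functors $\Theta_i$ are versions of the wall-crossing functors behind the braid group action of \cite{BR}. The idea of applying Hodge theory to a self-dual Koszul complex comes from \cite{Gin}. We were also guided by the study of Hodge filtrations on flag varieties in \cite{DV}.

\subsection{Organization}
Section~\ref{s:back} collects background, and Section~\ref{s:one} describes $E$ in codimension one. In Section~\ref{s:kos}, we show that the normalization of $E_w$ is Cohen--Macaulay. In Section~\ref{s:filt}, we filter $A$ by these normalizations and prove Theorems~\ref{thm:main} and~\ref{thm:K}. Section~\ref{s:comm} treats commuting schemes.

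\section{Background}\label{s:back}

\subsection{Schubert polynomials and Bruhat cells}
We identify $w$ with the matrix which has $1$'s in positions $(i,w(i))$. Thus $ws_i$ is obtained from $w$ by exchanging rows $i$ and $i+1$. We need the following standard specializations of double Schubert polynomials. Write $\mathbf y_v=(y_{v(1)},\ldots,y_{v(n)})$. Then
\begin{equation}\label{eq:vanish}
\Schub_w(\mathbf y_v;\mathbf y)=0\text{ unless }v\geq w,\qquad
\Schub_w(\mathbf y_w;\mathbf y)=\epsilon_w,
\end{equation}
where $\epsilon_w$ is the product of $y_{w(i)}-y_{w(j)}$ over all $i<j$ with $w(i)>w(j)$.

Let $O_w=B_-wB_+$. Its closure in $\Mat$ is the {\bf matrix Schubert variety} $X_w$. Write $N_\pm\subset B_\pm$ for the unipotent subgroups. Each element of $O_w$ has the form $n_-w\diag(\delta_1,\ldots,\delta_n)n_+$ with $n_\pm\in N_\pm$. Its minor $m_k$ in rows $1,\ldots,k$ and columns $w(1),\ldots,w(k)$ is $\pm\delta_{w(1)}\cdots\delta_{w(k)}$. So the $\delta_j$ are well-defined units on $O_w$. With $h_w=m_1\cdots m_n$, we have $O_w=X_w\cap\{h_w\neq0\}$.

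\subsection{Cohen--Macaulay modules}
See \cite{BH} for the facts in this subsection. We abbreviate maximal Cohen--Macaulay to MCM. Over a Gorenstein ring $R$, the functor $F\mapsto F^*=\Hom_R(F,R)$ is an exact duality on MCM modules, and their higher Ext groups into $R$ vanish. A nonzerodivisor $f\in R$ is regular on each MCM module $F$, and
\begin{equation}\label{eq:dualmod}
F^*/fF^*=\Hom_{R/f}(F/fF,R/f).
\end{equation}

\begin{lemma}\label{lem:acyclic}
Let $C$ be a bounded complex with finitely generated cohomology over a polynomial ring $S$. Suppose that $H^j(C)=0$ for $j>0$, that $\operatorname{Ext}^j_S(C,S)=0$ for $j>c$, and that the cohomology of $C$ is supported in codimension at least $c$. Then $H^j(C)=0$ for $j\neq0$, and $H^0(C)$ is zero or Cohen--Macaulay of pure codimension $c$.
\end{lemma}
\begin{proof}
At each prime, the minimal free complex representing $C$ lies in degrees $-c,\ldots,0$. By the acyclicity lemma of Peskine and Szpiro, it is a resolution. So $H^0(C)$ has projective dimension at most $c$ and codimension at least $c$.
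\end{proof}

\subsection{Logarithmic vanishing}
The next result is the reason that we work in characteristic zero.

\begin{theorem}\label{thm:vanish}
Let $Z$ be an affine variety and $h$ a nonzero regular function on $Z$. Let $\phi:V\to Z$ be a projective morphism from a smooth variety which is an isomorphism over $\{h\neq0\}$. Suppose that the reduced preimage $D$ of $\{h=0\}$ has simple normal crossings. Then for $p+q>\dim V$,
\[H^q(V,\Omega^p_V(\log D))=0\quad\text{and}\quad H^q(V,\Omega^p_V(\log D)(-D))=0.\]
\end{theorem}

The first vanishing is \cite[Theorem~32.1]{MP}, following Saito. The second is Steenbrink's theorem \cite[Theorem~2]{Ste}.

\section{The lower-upper scheme in codimension one}\label{s:one}

The group $H=B_-\times B_+$ acts on $E$ by $(b,c)\cdot(X,Y)=(bXc^{-1},cYb^{-1})$, and the functions $x_i$ and $y_j$ are invariant. Let
\[\Sigma_w=\{(w,\diag(\mathbf y)w^{-1}):\mathbf y\in\C^n\}\subset E_w^\circ.\]
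Part (1) of the next lemma is due to Knutson \cite{Knu}. We recall its proof because we need the same stratification.

\begin{lemma}\label{lem:one}
\begin{enumerate}
\item The scheme $E$ is a reduced complete intersection of dimension $n^2+n$, with components $E_w$. The set $H\cdot\Sigma_w$ is dense in $E_w$, so $\mathbf x=\mathbf y_w$ on $E_w$.
\item Each $E_w$ is regular in codimension one.
\item If $\epsilon_w$ vanishes on a prime divisor $Z\subset E_w$, then it does so to order one, and $Z\subset E_v$ for some $v<w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each $H$-orbit in $\Mat$ contains a partial permutation matrix $\tau$, say of rank $r$. Its tangent space at $\tau$ is spanned by the cells which lie weakly below a $1$ in its column or weakly right of a $1$ in its row. We have $(\tau,Y)\in E$ if and only if $Y^T$ vanishes in all of these cells, apart from the $1$'s themselves. So the part of $E$ over the orbit is a vector bundle of total dimension $n^2+r$. The $y_j$ indexed by occupied columns are independent linear functions on its fibers, and the other $y_j$ vanish.

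Since $E$ has $n^2-n$ equations, it is a complete intersection, and its components are the $E_w$.

Where the $y_j$ are distinct, unique elements of $N_-$ and $N_+$ conjugate $XY$ and $YX$ to diagonal matrices. After acting by them, $X$ and $Y$ intertwine these diagonal matrices. They are therefore supported on a permutation and its inverse. This identifies $E$ locally with an open subset of $N_-\times N_+\times\C^{2n}$. Thus $E$ is smooth at these points, and hence reduced. This description also shows that $H\cdot\Sigma_w$ is dense in $E_w$.

(2) and (3) Let $Z\subset E_w$ be a prime divisor. We may assume that $y_a=y_b$ on $Z$ for some $a<b$. By the dimension count above, at a general point of $Z$ we have $\det X\neq0$, and no other two of the $y_j$ agree. Let $i<j$ be the indices with $x_i=x_j=y_a$ there.

Near this point, there is a unique $g\in N_+$ with $g_{ab}=0$ so that $g^{-1}YXg$ is diagonal apart from position $(a,b)$. Indeed, one solves for the entries in order of their distance from the diagonal. The same holds for $XY$ and position $(j,i)$. After these changes of basis, $X$ and $Y$ each consist of one $2\times2$ block and $n-2$ blocks of size one. So $E$ is locally the product of an affine space with the lower-upper scheme for $n=2$. The two components correspond to permutations which differ by exchanging the values $a$ and $b$.

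It remains to treat $n=2$ with $\det X\neq0$. The locus $X_{11}\neq0$ is $E_{12}^\circ$, which is smooth. Near any other point, a unique element of $B_-$ brings us to
\[X=\begin{pmatrix}s&1\\1&0\end{pmatrix},\qquad YX=\begin{pmatrix}y_1&c\\0&y_2\end{pmatrix}.\]
The remaining equation is $(XY)_{12}=s(y_1-y_2-sc)=0$. Both components are smooth. On $E_{21}=\{s=0\}$, the function $y_2-y_1$ vanishes to order one, exactly along $E_{21}\cap E_{12}$.
\end{proof}

Write $R_w$ for the normalization of $\C[E_w]$, with its natural grading and $H$-action. The proof of (1) shows that $E_{w_0}$ is the linear space
\[X_{ij}=0\ \text{ for } i+j\leq n,\qquad Y_{ji}=0\ \text{ for } i+j>n+1.\]
Thus $R_{w_0}=\C[E_{w_0}]$, and its K-polynomial is given by \eqref{eq:top}.

\section{Logarithmic Koszul complexes}\label{s:kos}

\subsection{Resolutions of matrix Schubert varieties}
Let $P_i$ be the group generated by $B_-$ and $s_i$, and write $o$ for the base point of $P_i/B_-=\PP^1$. A one-dimensional $B_-$-module of degree $z_1^{a_1}\cdots z_n^{a_n}$ induces the line bundle $\OO(a_{i+1}-a_i)$. Thus $\pi_i$ computes Euler characteristics of induced bundles.

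Fix an expression $w=w_0s_{i_1}\cdots s_{i_k}$ with $\ell(w)=\ell(w_0)-k$, and let
\[V=P_{i_k}\times^{B_-}\cdots\times^{B_-}P_{i_1}\times^{B_-}X_{w_0}.\]
Since $X_{w_0}$ is the linear space $\{X_{ij}=0\text{ for }i+j\leq n\}$, this is a vector bundle over a Bott--Samelson variety. Multiplication gives a projective $H$-equivariant map $\phi:V\to X_w$.

Let $D\subset V$ be the locus where some group coordinate lies in $B_-$, or some antidiagonal entry of the last coordinate vanishes. This is an $H$-stable divisor with simple normal crossings. By the Bruhat decomposition, $\phi$ maps $V\setminus D$ isomorphically to $O_w$ and maps $D$ into $X_w\setminus O_w$. So Theorem~\ref{thm:vanish} applies with $h=h_w$.

\begin{lemma}\label{lem:can}
The line bundle $\omega_V(D)$ is trivial.
\end{lemma}
\begin{proof}
We show that it has a nowhere vanishing section on which $B_-$ acts with degree $\chi=\prod_i z_i^{i-1}$. For $k=0$, divide the standard volume form by the product of the antidiagonal entries.

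Suppose the claim holds for $(V,D)$, and let $V'=P_i\times^{B_-}V$, with boundary $D'$. Then $\omega_{V'}(D')$ is the pullback of $\omega_{\PP^1}(o)\otimes L_\chi$, where $L_\chi\cong\OO(1)$ is induced from $\chi$. This product has degree zero. By taking residues, we see that $B_-$ acts on its fiber at $o$ through $\chi$.
\end{proof}

\subsection{The normalizations are Cohen--Macaulay}
Introduce variables $\lambda_1,\ldots,\lambda_n$ and let $S=\C[X,Y,\lambda]$. We view $A$ as a quotient of $S$ via $\lambda_j\mapsto y_j$. On $V\times\Mat\times\C^n$, with coordinates $Y$ and $\lambda$ on the last two factors, define
\[\eta=\operatorname{tr}(Y\,d\phi)-\sum_{j=1}^n\lambda_j\frac{d\delta_j}{\delta_j}.\]
Each $\delta_j$ is a unit away from $D$, and $H$ rescales it. So $\eta$ is an $H$-invariant section of the pullback of $\Omega^1_V(\log D)$. Let $\Kos$ be its Koszul complex, which has $\bigwedge^jT_V(-\log D)$ in degree $-j$.

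\begin{proposition}\label{prop:CM}
The complex $R\Gamma(\Kos)$ has cohomology only in degree zero, where it is $R_w$. Furthermore, $R_w$ is an MCM $A$-module.
\end{proposition}
\begin{proof}
Let $C=R\Gamma(\Kos)$ and $d=\dim V$. We check the hypotheses of Lemma~\ref{lem:acyclic} with $c=n^2$.

By Lemma~\ref{lem:can}, $\bigwedge^jT_V(-\log D)\cong\Omega_V^{d-j}(\log D)$. This has no cohomology above degree $j$ by Theorem~\ref{thm:vanish}. So $H^j(C)=0$ for $j>0$.

Grothendieck duality gives
\[R\Hom_S(C,S)=R\Gamma(\Kos^\vee\otimes\omega_V)[d-n^2].\]
The term of $\Kos^\vee\otimes\omega_V$ in degree $p$ is $\Omega^p_V(\log D)(-D)$. By Theorem~\ref{thm:vanish}, this complex has no hypercohomology above degree $d$. So $\operatorname{Ext}^j_S(C,S)=0$ for $j>n^2$.

The Lie algebra of $H$ gives global sections of $T_V(-\log D)$. Pairing $\eta$ with those coming from matrix units gives, up to sign, the equations of $E$ and the functions
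\[y_j-\lambda_j\quad\text{and}\quad x_i-\lambda_{w(i)}.\]
Multiplication by each of these is null-homotopic on $\Kos$. So the cohomology of $C$ consists of $A$-modules, and these are supported in codimension at least $n^2$ in $\Spec S$.

By Lemma~\ref{lem:acyclic}, $C$ is an MCM $A$-module in degree zero. It is killed by each $x_i-y_{w(i)}$, so its only associated prime is that of $E_w$.

Over $O_w$, the section $\eta$ is a surjective linear function of $(Y,\lambda)$. Since $H$ is transitive on $O_w$, its zero scheme is $E_w^\circ$. Thus $H^0(C)[h_w^{-1}]=\C[E_w^\circ]$. The product on $\Kos$ makes $H^0(C)$ a subring of $\C[E_w^\circ]$, finite over $\C[E_w]$. It is Cohen--Macaulay, and it is regular in codimension one by Lemma~\ref{lem:one}(2). Therefore it is $R_w$.
\end{proof}

\subsection{A recursion}
In this subsection and in Section~\ref{s:filt}, a {\bf module} is a finitely generated $H$-equivariant $A$-module, unless another ring is specified.

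Let $f_i=(XY)_{i,i+1}$. Let $E^{(i)}=\Spec A_i$ be the complete intersection defined by all equations of $E$ except $f_i$. Then $A=A_i/(f_i)$, and $E^{(i)}$ is stable under $P_i\times B_+$. A module $F$ induces an equivariant sheaf $\widetilde F$ on
\[P_i\times^{B_-}E\subset P_i\times^{B_-}E^{(i)}=\PP^1\times E^{(i)}.\]
Define
\[\Gamma_iF=H^0(\widetilde F)\quad\text{and}\quad\Theta_iF=\Gamma_iF/f_i\Gamma_iF.\]
Say that $F$ is {\bf $i$-good} if $H^1(\widetilde F)=0$ and $\Gamma_iF$ is an MCM $A_i$-module. Extensions of $i$-good modules are $i$-good, and $\Theta_i$ preserves short exact sequences of $i$-good modules. If $F$ is graded and $i$-good, then $\K(\Theta_iF)=\theta_i\K(F)$.

\begin{proposition}\label{prop:rec}
Suppose $w(i)>w(i+1)$ and let $v=ws_i$. Then $R_w$ and $R_v$ are $i$-good, and $\Theta_iR_w\cong\Theta_iR_v$. There is an exact sequence of modules
\[0\to R_w\to\Theta_iR_w\to R_v\to0\]
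in which the first map multiplies degrees by $t$ and the second preserves degrees.
\end{proposition}
\begin{proof}
Let $(V,D,\eta,\Kos)$ be the data for $w$. Use primes for the data for $v$ on $V'=P_i\times^{B_-}V$. The projection to $\PP^1$ gives an exact sequence
\[0\to T_{\rm rel}\to T_{V'}(-\log D')\to L\to0,\]
where $T_{\rm rel}$ is induced from $T_V(-\log D)$ and $L$ is the pullback of $T_{\PP^1}(-o)$.

Since $w(i)>w(i+1)$, left multiplication by any $g\in N_-s_i$ maps $N_-w\diag(\delta)N_+$ into $N_-v\diag(\delta)N_+$. So $\delta_j'(gX)=\delta_j(X)$ for $X\in O_w$. It follows that the restriction of $\eta'$ to $T_{\rm rel}$ is induced from $\eta$ over $\PP^1\setminus\{o\}$, and hence everywhere. Its Koszul complex $\Kos_{\rm rel}$ is therefore induced from $\Kos$, and we have an exact sequence
\[0\to\Kos_{\rm rel}\to\Kos'\to\Kos_{\rm rel}\otimes L[1]\to0.\]
Now push forward to $\PP^1\times\Spec S$. By Proposition~\ref{prop:CM}, $\Kos_{\rm rel}$ becomes $\widetilde R_w$. So $\Kos'$ becomes the cone of an $H$-equivariant map
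\[\sigma:\widetilde R_w\otimes L\to\widetilde R_w.\]
This map has degree $t$, since $\eta'$ is linear in $(Y,\lambda)$.

Let $\xi$ be the vector field on $V'$ given by the matrix unit $e_{i+1,i}\in\operatorname{Lie}B_-$. Then $\eta'(\xi)=f_i$. On $\PP^1$, this vector field has a double zero at $o$. Its image $\nu$ in $L$ therefore vanishes only at $o$, and does so to order one. The Koszul complex of $\eta'$ on $T_{\rm rel}\oplus\OO\xi$ is the cone of $f_i$ on $\Kos_{\rm rel}$. It maps to $\Kos'$, inducing the identity on $\Kos_{\rm rel}$ and $\nu$ on the quotient. Thus
\[\sigma\circ\nu=f_i.\]

The sheaf $\widetilde R_w$ is the direct image of the structure sheaf of the variety $P_i\times^{B_-}\Spec R_w$. The function $f_i$ is nonzero on this variety, since $x_i\neq x_{i+1}$ on $E_w$. So $f_i$ and $\sigma$ are injective, and we obtain
\[0\to\coker\nu\to\widetilde R_w/f_i\widetilde R_w\to\coker\sigma\to0.\]
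As $H$ acts trivially on the fiber of $T_{\PP^1}(-o)$ at $o$, we have $R\Gamma(\coker\nu)=R_w$. By Proposition~\ref{prop:CM}, $R\Gamma(\coker\sigma)=R_v$. So the middle term has no $H^1$, and its $H^0$ is an extension of $R_v$ by $R_w$.

It follows that $f_i$ acts surjectively on $H^1(\widetilde R_w)$, which then vanishes by the graded Nakayama lemma. The extension is therefore $\Theta_iR_w$. It is MCM over $A$, and $f_i$ is regular on $\Gamma_iR_w$, so $\Gamma_iR_w$ is MCM over $A_i$.

It remains to treat $R_v$. It is a quotient of the $P_i$-equivariant $A_i$-module $\Gamma_iR_w$. So $\widetilde R_v$ is a quotient of $\OO_{\PP^1}\otimes\Gamma_iR_w$, and $H^1(\widetilde R_v)=0$. Since $s_i\Sigma_w=\Sigma_v$, we have $P_iE_w=P_iE_v$. The normal varieties $P_i\times^{B_-}\Spec R_w$ and $P_i\times^{B_-}\Spec R_v$ map properly onto this variety. Both maps are birational: at a general point, the coordinate in $\PP^1$ is the eigenline of the $2\times2$ diagonal block of $XY$ with eigenvalue $y_{w(i+1)}$, respectively $y_{v(i+1)}$. Thus $\Gamma_iR_w$ and $\Gamma_iR_v$ are both the normalization of $\C[P_iE_w]$.
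\end{proof}

In particular, the polynomials $\K(R_w)$ satisfy \eqref{eq:top} and \eqref{eq:rec}.

\section{A filtration by Schubert polynomials}\label{s:filt}

\subsection{An identity of K-polynomials}
We begin with a standard symmetrization argument for Demazure--Lusztig operators.

\begin{lemma}\label{lem:sum}
We have $\sum_{w\in S_n}t^{\ell(w)}\K(R_w)=\K(A)$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the left side and $\Pi=\prod_{i<j}(1-tz_i/z_j)$. Since $E$ is a complete intersection,
\[\K(A)=\Pi\prod_{a<b}(1-tu_b/u_a).\]
Pairing $w$ with $ws_i$ and applying \eqref{eq:rec} shows that $\Phi$ is in the image of each $\theta_i$. So $\Phi/\Pi$ is symmetric in $\mathbf z$.

Define $\pi(g)=\sum_{v\in S_n}v\big(g\prod_{i<j}z_j/(z_j-z_i)\big)$. Then $\pi\pi_i=\pi$ and $\pi_i\theta_i=(1+t)\pi_i$, so $\pi\K(R_w)$ is independent of $w$. Also, $\pi(\Pi)=\sum_wt^{\ell(w)}$ by \cite[III.1]{Mac}. Applying $\pi$ to $\Phi$, we conclude that $\Phi/\Pi=\pi\K(R_{w_0})$. By \eqref{eq:top},
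\[\pi\K(R_{w_0})=\frac{\det(g_i(z_k))}{\prod_{i<j}(z_j-z_i)},\qquad g_i(z)=\prod_{j\leq n-i}(1-z/u_j)\prod_{j>n+1-i}(z-tu_j).\]
Each $g_i$ has degree $n-1$, so this ratio is independent of $\mathbf z$. At $z_k=u_{n+1-k}$ the matrix is triangular, and the ratio is $\prod_{a<b}(1-tu_b/u_a)$.
\end{proof}

\subsection{The filtration}
Given an upper set $U$, let $I_U\subseteq A$ be the ideal of functions which vanish on $E_v$ for all $v\notin U$.

\begin{proposition}\label{prop:filt}
If $w$ is a minimal element of an upper set $U$, then $g\mapsto g|_{E_w}/\epsilon_w$ is an isomorphism of modules
\[I_U/I_{U\setminus\{w\}}\to R_w.\]
It sends $\Schub_w(\mathbf x;\mathbf y)$ to $1$.
\end{proposition}
\begin{proof}
If $g\in I_U$, then $g$ vanishes on $E_v$ for all $v<w$. By Lemma~\ref{lem:one}, $g/\epsilon_w$ has no pole along any prime divisor of $E_w$, so it lies in $R_w$. The resulting map is injective and equivariant, and it divides degrees by $t^{\ell(w)}$.

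Extend $U\setminus\{w\}\subset U$ to a maximal chain of upper sets. This filters $A$, and the subquotients embed in the shifted modules $R_v$, one for each $v\in S_n$. By Lemma~\ref{lem:sum}, the Hilbert series of these shifted modules sum to that of $A$. So each embedding is surjective. The last statement follows from \eqref{eq:vanish}.
\end{proof}

\subsection{Normality}
Call a module {\bf standard} if it has a finite filtration by submodules in which each subquotient is equivariantly isomorphic to some $R_w$. Standard modules are MCM. Call their duals $F^*$ {\bf costandard}. By Proposition~\ref{prop:filt}, the modules $I_U$ and $A/I_U$ are standard.

\begin{lemma}\label{lem:theta}
Standard and costandard modules are $i$-good, and $\Theta_i$ preserves both classes. Furthermore, $\Theta_iA\cong A\oplus A$ equivariantly.
\end{lemma}
\begin{proof}
For standard modules, this follows from Proposition~\ref{prop:rec}.

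The scheme $P_i\times^{B_-}E$ is a Cartier divisor in $\PP^1\times E^{(i)}$. Its ideal sheaf is induced from $f_iA_i$, so it is equivariantly isomorphic to the pullback of $\omega_{\PP^1}$. By adjunction, its relative dualizing sheaf over $E^{(i)}$ is equivariantly trivial. For standard $F$, Grothendieck duality therefore gives
\[R\Gamma(\widetilde{F^*})=R\Hom_{A_i}(\Gamma_iF,A_i).\]
Since $\Gamma_iF$ is MCM, $F^*$ is $i$-good. By \eqref{eq:dualmod}, $\Theta_i(F^*)\cong(\Theta_iF)^*$, which is costandard.

The same description of the ideal sheaf gives an exact sequence
\[0\to A_i\to\Gamma_iA\to H^1(\omega_{\PP^1})\otimes A_i=A_i\to0.\]
The invariant $x_i\in A$ defines an invariant element of $\Gamma_iA$. Its image on the right is a constant, since $x_i$ and $f_i$ are both quadratic. Over a general point of $\Sigma_w$, this element takes different values at $o$ and at $s_io$. So it does not come from $A_i$, and the constant is nonzero. Thus $1$ and $x_i$ form an invariant basis of $\Gamma_iA$.
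\end{proof}

\begin{proposition}\label{prop:normal}
For all $w\in S_n$, we have $R_w=\C[E_w]$.
\end{proposition}
\begin{proof}
Write $w=w_0s_{i_1}\cdots s_{i_k}$ as before, and let $\Theta=\Theta_{i_k}\cdots\Theta_{i_1}$.

Since $A$ is reduced, the kernel of the surjection $A\to R_{w_0}$ is the annihilator of $I_{\{w_0\}}$. This is $(A/I_{\{w_0\}})^*$, which is costandard. Applying Lemma~\ref{lem:theta} $k$ times gives an equivariant surjection
\[A^{\oplus2^k}\cong\Theta A\to\Theta R_{w_0}.\]
By Proposition~\ref{prop:rec} and induction on $k$, there is also a surjection $\Theta R_{w_0}\to R_w$ with standard kernel. Therefore $R_w$ is generated over $A$ by $H$-invariant elements.

An invariant element of $R_w$ restricts to a polynomial in $\mathbf y$ on $\Sigma_w$. Since $H\cdot\Sigma_w$ is dense, it equals this polynomial, and so it lies in the image of $A$. Thus $A\to R_w$ is surjective.
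\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:K}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) This follows from Propositions~\ref{prop:CM} and~\ref{prop:normal}.

(2) By Propositions~\ref{prop:filt} and~\ref{prop:normal}, the module $I_U/I_{U\setminus\{w\}}$ is generated by $\Schub_w(\mathbf x;\mathbf y)$. So $I_U$ has the stated generators, by induction on $|U|$. The ring $A/I_U$ is standard, hence Cohen--Macaulay. Dualizing $0\to I_U\to A\to A/I_U\to0$ shows that $A/\operatorname{Ann}(I_U)\cong I_U^*$ is Cohen--Macaulay as well. This is the coordinate ring of $\bigcup_{w\in U}E_w$.

(3) Take $U=S_n\setminus\{\id\}$. Each $x_i-y_i$ lies in $I_U$. By \eqref{eq:vanish}, each generator $\Schub_v$ of $I_U$ lies in $(x_1-y_1,\ldots,x_n-y_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
By Proposition~\ref{prop:normal}, $\K_w=\K(R_w)$. Now apply Proposition~\ref{prop:rec}.
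\end{proof}

\section{Commuting schemes}\label{s:comm}

\subsection{Proof of Theorem~\ref{thm:gl}}
We use the degeneration from \cite{Knu}.

\begin{proof}
Give $X_{ij}$ weight $n+1-j$ and $Y_{ij}$ weight $n+1+i$. The form of highest weight in $(XY-YX)_{ij}$ is $(XY)_{ij}$ if $i<j$, it is $-(YX)_{ij}$ if $i>j$, and it is $x_i-y_i$ if $i=j$. By Theorem~\ref{thm:main}(3), these forms generate the prime ideal $J_0$ of $E_{\id}$. So $\operatorname{in}(J)\supseteq J_0$.

Simultaneously diagonalizable pairs form a set of dimension $n^2+n$. Thus
\[\dim\C[X,Y]/\operatorname{in}(J)=\dim\C[X,Y]/J\geq n^2+n=\dim E_{\id}.\]
Since $J_0$ is prime, $\operatorname{in}(J)=J_0$.

Homogenizing $J$ with a new variable $e$ gives a positively graded ring $\mathcal R$ in which $e$ is a nonzerodivisor and $\mathcal R/(e)=\C[E_{\id}]$. This quotient is a normal Cohen--Macaulay domain, and hence so is $\mathcal R$. Since $\mathcal R[e^{-1}]\cong(\C[X,Y]/J)[e,e^{-1}]$, the theorem follows.
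\end{proof}

\subsection{Proof of Theorem~\ref{thm:lie}}
Let $G$ be a connected reductive group with Lie algebra $\g$. Fix a Borel subgroup $B$ and a maximal torus $T\subset B$, with Lie algebras $\bb$ and $\ft$. Let $\mathfrak n=[\bb,\bb]$, and let $W$ be the Weyl group. Write $\mathfrak C\subset\g\times\g$ for the commuting scheme, and consider the proper map
\[p:\mathcal V=G\times^B(\bb\times\bb)\to\g\times\g.\]
On $\mathcal V$, the commutator is a section of the bundle induced from $\mathfrak n$, and hence also of the bundle induced from $\bb$. Write $\Kos_{\mathfrak n}$ and $\Kos_\bb$ for the two Koszul complexes. Write $\Kos_\g$ for the Koszul complex of the commutator on $\g\times\g$, so that $H^0(\Kos_\g)=\C[\mathfrak C]$.

\begin{theorem}[{\cite[Theorems~1.3.4 and~1.6.1]{Gin}}]\label{thm:gin}
The complex $R\Gamma(\Kos_{\mathfrak n})$ has cohomology only in degree zero. There it is the coordinate ring $Q$ of the normalization of the isospectral commuting variety. This is a normal Cohen--Macaulay domain which is a finite extension of $\C[\mathfrak C_{\rm red}]$.
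\end{theorem}

We will split $\C[\mathfrak C]$ off from $Q$ by a transfer map. Similar maps occur in coherent Springer theory \cite{BCHN}.

\begin{lemma}\label{lem:split}
The ring $\C[\mathfrak C]$ is a direct summand of $Q$ as a $\C[\g\times\g]$-module.
\end{lemma}
\begin{proof}
The bundle induced from $\bb/\mathfrak n$ is trivial. So $\Kos_\bb$ has a filtration with subquotients $\bigwedge^j\ft^*\otimes\Kos_{\mathfrak n}[j]$ for $j\geq0$, where $j=0$ is the top quotient. By Theorem~\ref{thm:gin}, $H^0(Rp_*\Kos_\bb)=Q$.

Restriction of linear forms from $\g$ to $\bb$ gives a map $\alpha:\Kos_\g\to Rp_*\Kos_\bb$. We claim that both complexes are self-dual for
\[\mathbb D=R\mathcal Hom(-,\OO_{\g\times\g})[\dim\g].\]
This is clear for $\Kos_\g$. On $\mathcal V$, we have
\[\Kos_\bb^\vee\cong\Kos_\bb\otimes\det\bb\,[-\dim\bb],\qquad\omega_{\mathcal V}\cong\det\mathfrak n\otimes(\det\bb)^{-2}\cong(\det\bb)^{-1}.\]
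Since $p$ has relative dimension $\dim\bb-\dim\g$, the claim follows from Grothendieck duality. We obtain a map
\[\beta=\mathbb D\alpha:Rp_*\Kos_\bb\to\Kos_\g.\]
On $H^0$, the composite $\beta\alpha$ is multiplication by some $c\in\C[\mathfrak C]$. It is enough to show that $c$ is a unit.

Consider the open set of pairs $(a,b)$ which have a regular semisimple linear combination, and let $\mathfrak C^\circ$ be its intersection with $\mathfrak C$. This is dense in $\mathfrak C$ by Richardson's irreducibility theorem \cite{Ric}. The action of $\mathrm{SL}_2$ on pairs preserves the commutator, so locally we may assume that $a$ itself is regular semisimple.

Pull back along the smooth surjection $G\times\ft^{\rm reg}\times\g\to\g^{\rm rs}\times\g$. The commutator becomes $\sum_\gamma\gamma(a)b_\gamma e_\gamma$, where $\gamma$ runs over the roots. So $\Kos_\g$ becomes the Koszul complex of the coordinates $b_\gamma$, together with $\dim\ft$ zeros. The space $\mathcal V$ becomes the disjoint union of the subvarieties $\{b\in\bb'\}$, one for each Borel subalgebra $\bb'\supset\ft$. On each of these, $\Kos_\bb$ is the Koszul complex of the remaining $b_\gamma$ and the same zeros. Thus each of the $|W|$ components of $\alpha$ is a quasi-isomorphism. The self-duality of $\Kos_\bb$ is local on $\mathcal V$, so the same holds for each component of $\beta$.

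This description shows that $\mathfrak C^\circ$ is smooth. It also shows that the commuting locus in $\mathcal V$ over $\mathfrak C^\circ$ is an \'etale cover of degree $|W|$. The cover is $G/T\times(\ft\times\ft)^\circ$, where $(\ft\times\ft)^\circ$ is the set of pairs which are not both killed by any root. Over $\mathfrak C^\circ$, the map $H^0(\alpha)$ is the pullback to this cover. The map $H^0(\beta)$ is $g\mapsto\operatorname{tr}(\widetilde c\,g)$ for a unique function $\widetilde c$ on the cover. By the previous paragraph, $\widetilde c$ vanishes nowhere.

The complement of $(\ft\times\ft)^\circ$ has codimension at least two, so $\widetilde c$ extends to a unit on $G/T\times\ft\times\ft$. This is a bundle of affine spaces over the projective variety $G/B$, so $\widetilde c$ is a nonzero constant. Thus $c=|W|\,\widetilde c$ on $\mathfrak C^\circ$. It follows that $c-|W|\,\widetilde c$ is nilpotent, and $c$ is a unit.
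\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
By Theorem~\ref{thm:gin} and Lemma~\ref{lem:split}, $\C[\mathfrak C]$ is a direct summand of a Cohen--Macaulay module which is killed by the nilradical of $\C[\mathfrak C]$. So $\C[\mathfrak C]$ is Cohen--Macaulay and reduced, and hence a domain.

Let $g$ be an element of its fraction field which is integral over it. Then $g\in Q$, since $Q$ is normal. Clearing denominators shows that $\beta(g\,\alpha(1))=gc$. Thus $gc\in\C[\mathfrak C]$, and so $g\in\C[\mathfrak C]$.
\end{proof}

\end{document}
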